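\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mn}{\medskip\noindent}

\title{Exact packings of logarithmic cliques\\ in the random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Acan and Kahn showed that edge-disjoint cliques of nearly maximum size can cover only a vanishing fraction of $G_{n,1/2}$. We determine how large the cliques can be if nothing is to be lost beyond what divisibility forces. Let $k^*=2\ln n/\ln(2e)$. With high probability, for every $3\le k\le(1-\eps)k^*$, the maximum number of edge-disjoint $k$-cliques in $G_{n,1/2}$ is exactly
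\[
\Big\lfloor \frac1k\sum_v\Big\lfloor\frac{d(v)}{k-1}\Big\rfloor\Big\rfloor,
\]
while for $k\ge(1+\eps)k^*$ a constant fraction of the edges must be missed. The formula comes from an extension of Keevash's decomposition theorem for random and quasirandom graphs from cliques of fixed size to cliques of logarithmic size.
\end{abstract}

\section{Introduction}

A \emph{packing} is a family of edge-disjoint $k$-cliques of a graph $G$, and its \emph{leave} is the graph of uncovered edges. Let $\nu_k(G)$ be the largest size of a packing. A vertex $v$ lies in at most $\lfloor d(v)/(k-1)\rfloor$ members of a packing, so
\[
\nu_k(G)\le J_k(G):=\Big\lfloor \frac1k\sum_v\Big\lfloor\frac{d(v)}{k-1}\Big\rfloor\Big\rfloor .
\]

For $G=G_{n,1/2}$ and $k$ just below the clique number (so $k\sim2\log_2n$), the parameter $\nu_k$ was used by Bollob\'as \cite{Bol} to find the asymptotics of the chromatic number. Alon and Spencer \cite{AS} conjectured that in this range the upper bound above has the right order, $n^2/k^2$. Acan and Kahn \cite{AK} disproved this by showing that $\nu_k=O(n^2/k^3)$, and Griffiths and Mattos \cite{GM} gave a lower bound of the same order.

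The picture for fixed $k$ is very different. Frankl and R\"odl \cite{FR} found packings with leave of size $o(n^2)$, and Keevash's theorem on designs \cite{Kee} (see also \cite{GKLO}) shows that divisibility is the only obstacle to covering everything. Delcourt, Kelly and Postle \cite{DKP}, addressing questions of Yuster \cite{Yus}, obtained leaves of size $O(n)$ even in fairly sparse random graphs. Guo, Patton and Warnke \cite{GPW} partitioned $G_{n,1/2}$ into $O(n^2/\log^2n)$ cliques, but theirs shrink as the graph is used up. To our knowledge the following has remained open, even as to order of magnitude.

\begin{question}
How large can $k$ be if we are to have $\nu_k(G_{n,1/2})=J_k(G_{n,1/2})$?
\end{question}

The independence heuristic of \cite{AK} suggests an answer. Choose $M/\binom k2$ random $k$-cliques of $G_{n,1/2}$, where $M$ is the number of edges. If their edges behaved like $M$ independent samples, they would be distinct with probability $M!/M^M\approx e^{-M}$. So we may hope to cover everything while the number of $k$-cliques is well above $e^{\binom k2}$, that is, up to
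\[
k^*:=\frac{2\log n}{\log(2e)}\approx0.819\log_2n .
\]
Our main result confirms this.

\begin{thm}\label{Main}
For each $\eps>0$ there is a $c>0$ such that w.h.p.\ $G=G_{n,1/2}$ satisfies

\smallskip\noindent
{\rm(a)} $\nu_k(G)=J_k(G)$ for all $3\le k\le(1-\eps)k^*$;

\smallskip\noindent
{\rm(b)} $\nu_k(G)\le(1-c)J_k(G)$ for all $k\ge(1+\eps)k^*$.
\end{thm}

Part (b) is a counting argument. Most of our work goes into (a), which follows from a decomposition theorem. Call a graph \emph{divisible} if its degrees are multiples of $k-1$ and its number of edges is a multiple of $\binom k2$. Call it \emph{decomposable} if it has a packing with empty leave.

\begin{thm}\label{Dec}
There is an absolute constant $C$ for which the following holds. Fix $p,\eps\in(0,1)$, let
\begin{equation}\label{krange}
3\le k\le(1-\eps)\frac{2\log n}{\log(e/p)},
\end{equation}
and let $G$ be a graph on $[n]$. Suppose that either

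\smallskip\noindent
{\rm(i)} $p^k\ge n^{-1+\eps}$ and $G=G_{n,p}$; or

\smallskip\noindent
{\rm(ii)} $p^{2k}\ge n^{-1+\eps}$ and any $j\le2k+6$ vertices of $G$ have $(1\pm n^{-\eps})p^jn$ common neighbors.

\smallskip\noindent
Then every divisible $G'\subseteq G$ with $\Delta(G-G')\le n/\log^Cn$ is decomposable. In case {\rm(i)} this holds w.h.p., simultaneously for all such $k$. In case {\rm(ii)} it holds for large $n$.
\end{thm}

\noindent
For example, (ii) and Weil's bound show that a large Paley graph on $n$ vertices is decomposable whenever it is divisible and $3\le k\le(1/4-\eps)\log_2n$. The inequality in (i) follows from \eqref{krange} when $p\ge1/e$. For smaller $p$ it is a real restriction, and we do not know whether it can be dropped.

\mn
Let us see at once why Theorem~\ref{Dec} implies Theorem~\ref{Main}(a). W.h.p.\ $G=G_{n,1/2}$ has two simple properties. First, any two disjoint sets of size $n^{1/3}$ are joined by at least $n^{2/3}/4$ edges. Second, for each $k$ in our range, every vertex has at least $\sqrt n/4$ neighbors whose degrees are not multiples of $k-1$. (Fix $\sqrt n$ of its neighbors, and expose last the edges joining these to one further vertex.)

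Let $r_v$ be the remainder of $d(v)$ modulo $k-1$. Then add $k-1$ to $j$ of the $r_v$'s, where $j$ is the remainder of $\sum\lfloor d(v)/(k-1)\rfloor$ modulo $k$. Now $r_v<2k$, and $\sum r_v=2e(G)-k(k-1)J_k(G)$ is even. It suffices to find $R\subseteq G$ with degrees $r_v$, since then $G-R$ is divisible and has $\binom k2J_k(G)$ edges.

Take a largest $R\subseteq G$ with $d_R(v)\le r_v$ for all $v$. If equality fails somewhere, then by parity there are $u,v$ (possibly equal) at which we can afford one more edge each. By maximality, each $(G-R)$-neighbor $a$ of $u$ or $v$ with $r_a>0$ lies on an edge of $R$. So we can greedily choose disjoint edges $a_ib_i,a_i'b_i'$ ($i\le n^{1/3}$) of $R$, avoiding $u$ and $v$, with $ua_i,va_i'\in G-R$. Some $b_ib_{i'}'$ lies in $G-R$. Replacing $a_ib_i,a_{i'}'b_{i'}'$ by $ua_i,b_ib_{i'}',a_{i'}'v$ enlarges $R$, a contradiction.\qed

\mn
There are two difficulties in proving Theorem~\ref{Dec}. The first is that the usual nibble does not give even an approximate decomposition. It keeps the uncovered graph random-looking, and for $k=\Theta(\log n)$ such a graph runs out of $k$-cliques at the \emph{constant} density $n^{-2/k}$.

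We will instead use up different edges at different times. When one of our cliques is chosen, the probabilities that its various edges are still available will be spread evenly over $(0,1]$. Their geometric mean is then about $1/e$, however late in the process we are, and this is the $e$ in $k^*$. The idea is a relative of \emph{spatial coupling} in coding theory and hashing \cite{KRU,Wal}. The next theorem turns any suitable timetable into a packing. For a weighting $x$ of $k$-cliques and a vertex set $S$, let $x(S)=\sum_{K\supseteq S}x(K)$.

\begin{thm}\label{Nib}
Fix $\gamma>0$, and let $k\ge3$, $T$ and $1/\eta\ge4$ all be $n^{o(1)}$. Let $x_1,\ldots,x_T$ be nonnegative weightings of the $k$-cliques of a graph $H$ on $[n]$, and for $e\in H$ set $\rho_\tau(e)=1-\sum_{\sigma\le\tau}x_\sigma(e)$. Suppose that each $\rho_T(e)$ is at least $\eta$, that each $x_\tau(e)$ is zero or at least $\eta$, and that
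\begin{equation}\label{spread}
x_\tau(S)\le n^{-\gamma|S|}\prod_{e\subseteq S}\rho_\tau(e)
\end{equation}
for all $\tau$ and all cliques $S$ with $|S|\ge3$. Then $H$ has a packing in whose leave each vertex $v$ has degree at most
\[
2\sum_{e\ni v}\rho_T(e)+5\eta n\log(1/\eta).
\]
\end{thm}

The second difficulty is exactness. Our overall plan is the refined absorption of Delcourt and Postle \cite{DP,DKP}. However, their results are for fixed $k$, while we need absorbers of size polynomial in $k$ that are sparse enough to occur in $G_{n,1/2}$ all the way to $k^*$. We construct these from scratch.

\mn
\emph{Outline.}
Section~\ref{Prelim} isolates the one property of $G$ that we use. Theorem~\ref{Dec} is proved in Section~\ref{PDec}, assuming Theorem~\ref{Nib} and an absorption statement, Theorem~\ref{Abs}. These two are proved in Sections~\ref{PNib} and~\ref{PAbs}. Section~\ref{UB} proves Theorem~\ref{Main}(b).

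\mn
\emph{Usage.}
Logarithms are natural unless a base is shown, and $L=\log n$; note that \eqref{krange} gives $k\le2L$. We take $n$ large and omit immaterial roundings. ``W.h.p.'' means with probability $1-o(1)$. Graphs are identified with their edge sets, and $E(S)$ is the set of pairs in a vertex set $S$. Implied constants may depend on $p$ and $\eps$, but exponents written $O(1)$ are absolute.

\section{Preliminaries}\label{Prelim}

Besides the Chernoff bounds, we use two standard inequalities (see \cite[Ch.~2]{JLR}). Hoeffding's inequality says that a sum of at most $m$ independent variables, each confined to an interval of length $b$, exceeds its mean by $t$ with probability at most $\exp[-2t^2/(mb^2)]$. For Janson's inequality, let $X$ count the members of a list of nonempty graphs that lie in $G_{n,p}$. Let $\bar\Delta$ be the expected number of ordered pairs of them, equal or not, that share an edge and both lie in $G_{n,p}$. Then $\pr(X\le\E X-t)\le\exp[-t^2/(2\bar\Delta)]$.

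From now on $p,\eps,k$ are as in \eqref{krange}. We may assume $\eps<1/3$, and we set $\delta=\eps/20$.

A \emph{rooted graph} $\Gamma$ is a graph with a distinguished independent set of \emph{roots}. It is \emph{$d$-sparse} if it has an orientation in which roots have outdegree $0$ and all other vertices have outdegree at most $d$. Suppose its roots have been placed at distinct vertices of $G$. A \emph{copy in} $U\subseteq[n]$ is an extension of this placement to an injective homomorphism $\Gamma\to G$ taking the nonroots into $U$.

Call $U$ \emph{good} if, for every $(k+3)$-sparse $\Gamma$ with at most $n^\delta$ vertices and every placement of its roots, the number of copies in $U$ is
\[
(1\pm n^{-\delta})\,|U|^{a}p^{e(\Gamma)},
\]
where $a$ is the number of nonroots. Call $G$ \emph{rich} if, for each positive integer $m\le n^\delta$, the set obtained by keeping vertices independently with probability $1/m$ is good with probability at least $1-1/n$. In particular $[n]$ is then good.

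\begin{lem}\label{Rich}
The graphs in Theorem~\ref{Dec} are rich (in case {\rm(i)}, w.h.p.\ for all the permitted $k$).
\end{lem}

\begin{proof}
(i) It is enough to treat the largest $k$. Fix $U$ with $|U|\ge n^{1-\delta}/2$, so that $|U|p^{k+3}\ge n^{18\delta}$. Fix $\Gamma$ and a placement, let $X$ count copies in $U$, and let $\mu=|U|^ap^{e(\Gamma)}$. Then $\E X=(1-o(n^{-\delta}))\mu$, and we may assume $\Gamma$ has an edge.

Suppose we have listed at most $n^{4\delta}$ potential copies, and let $W$ be the set of images of their nonroots. A further potential copy with $w$ nonroots in $W$ shares at most $(k+3)w$ edges with those listed. Given that the listed copies are present, the expected number of such further copies is therefore at most
\[
\tbinom aw|W|^w|U|^{a-w}p^{e(\Gamma)-(k+3)w}\le\mu n^{-12\delta w}.
\]
Hence $\E X^j\le(1+2n^{-12\delta})^j\mu^j$ for $j=n^{4\delta}$, and $\bar\Delta\le2n^{-12\delta}\mu^2$. By the inequalities of Markov and Janson, $|X-\mu|>n^{-\delta}\mu$ has probability $\exp[-\Omega(n^{3\delta})]$. There are only $\exp[O(n^{2\delta})]$ choices of $\Gamma$ and the placement, so $U$ fails to be good with probability $\exp[-\Omega(n^{3\delta})]$. Now average over random $U$ and apply Markov's inequality for each $m$.

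(ii) Any $w$ nonroots span, together with the roots, at most $(k+3)w$ edges. So the nonroots can be ordered so that each has at most $2k+6$ neighbors among the roots and its predecessors. By Chernoff's bound, with probability at least $1-1/n$ any $j\le2k+6$ vertices have $(1\pm n^{-3\delta})p^j|U|\ge n^{18\delta}$ common neighbors in the random set $U$. Counting copies one vertex at a time shows that $U$ is then good.
\end{proof}

A \emph{gadget} is a $(k+1)$-sparse rooted graph with at least one root and at most $n^\delta$ vertices, in which each nonroot is adjacent to at most two roots. The basic example is the \emph{anti-edge} on $uv$, namely $K_k$ minus the edge $uv$, with roots $u,v$.

\begin{lem}\label{Robust}
Let $U$ be good and let $\Gamma$ be a gadget with at most $\Lambda$ vertices and placed roots. Suppose $|W|\le\beta|U|$, and let $F$ be a graph in which every vertex has at most $\beta|U|$ neighbors in $U$. Then the proportion of copies in $U$ that use an edge of $F$ or have a nonroot in $W$ is $O(\Lambda^2\beta)$.
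\end{lem}

\begin{proof}
Turn $i\le2$ nonroots into roots, delete the at most five edges now joining roots, and direct the other edges at the new roots towards them. The result is $(k+3)$-sparse. So the proportion of copies in which these $i$ vertices have prescribed images is $O(|U|^{-i})$. Sum over the vertices and edges of $\Gamma$ and their forbidden images.
\end{proof}

\begin{lem}\label{Greedy}
Suppose we have a list of gadgets, each with at most $\Lambda$ vertices, with placed roots, and with an assigned good set of size at least $\theta n$. Suppose that each vertex of $G$ is a root of at most $\alpha n$ of them, that $\Delta(F)\le\alpha n$, and that
\[
\alpha\ge1/n,\qquad \Lambda^3\sqrt\alpha=o(\theta).
\]
Then the gadgets have edge-disjoint copies in their assigned sets, avoiding the edges of $F$, whose union has maximum degree at most $3\Lambda\sqrt\alpha\,n$.
\end{lem}

\begin{proof}
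Choose the copies one by one, never putting a nonroot at a vertex that has already received $\sqrt\alpha\,n$ nonroots. There are at most $\alpha n^2$ gadgets, so at most $\Lambda\sqrt\alpha\,n$ vertices are ever barred. Each vertex lies in at most $3\sqrt\alpha\,n$ copies, which gives the degree bound. At each step Lemma~\ref{Robust}, with $\beta=4\Lambda\sqrt\alpha/\theta$, supplies the next copy.
\end{proof}

\section{Proof of Theorem~\ref{Dec}}\label{PDec}

We deduce the theorem from the next two statements.

\begin{thm}\label{Approx}
If $G$ is rich, $H\subseteq G$ and $\Delta(G-H)\le n/L^{20}$, then $H$ has a packing whose leave has maximum degree at most $n/L^{\omega(1)}$.
\end{thm}

\begin{thm}\label{Abs}
There is an absolute constant $C_0\ge21$ with the following property. If $G$ is rich, $X\subseteq F\subseteq G$ and $\Delta(F)\le n/L^{C_0}$, then there is an $A\subseteq G-F$ with $\Delta(A)\le n/L^{21}$ such that $A\cup Y$ is decomposable for every divisible $Y\subseteq X$.
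\end{thm}

\begin{proof}[Proof of Theorem~\ref{Dec} (given Theorems~\ref{Approx} and~\ref{Abs})]
By Lemma~\ref{Rich} we may assume $G$ is rich. Let $C=4C_0+7$ and $r=\lceil3L^{C_0}\rceil$. A random assignment partitions $[n]$ into good sets $U_{ab}$ ($a,b\in[r]$), each of size $(1+o(1))n/r^2$. We regard these as the cells of an $r\times r$ array. Let $X$ consist of the edges of $G'$ whose ends lie in a common row or column. Apply Theorem~\ref{Abs} with $F=X\cup(G-G')$ to get $A$. Then apply Theorem~\ref{Approx} to $H=G'-X-A$, getting a packing whose leave $R$ has $\Delta(R)\le n/L^C$.

For each $uv\in R$ take an anti-edge on $uv$, and assign it the cell in the row of $u$ and the column of $v$. Lemma~\ref{Greedy}, with $\Lambda=k$, $\alpha=L^{-C}$ and $\theta=1/(2r^2)$, gives edge-disjoint copies of these in $G'$. The copies lie in $X$, and they complete the edges of $R$ to $k$-cliques.

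What remains of $G'$ is $A\cup Y$ for some $Y\subseteq X$. Both $G'$ and $A$ are divisible (the latter by the case of the empty graph in Theorem~\ref{Abs}). Hence $Y$ is divisible, and $A\cup Y$ is decomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Approx} (given Theorem~\ref{Nib})]
We will build a sequence of large vertex sets, called blocks, covering almost every pair exactly $q$ times. A typical block will be the first to cover about a $1/q$ fraction of its pairs, the second to cover another $1/q$ fraction, and so on. The weighting $x_\tau$ will live on the $\tau$th block.

\mn
\emph{Blocks.}
Let $g=\lceil L^{1/4}\rceil$ and $s=\lceil L^{\log L}\rceil$, and let $q$ be a prime in $[s^4,2s^4]$. Let $\Q$ be the space of homogeneous quadratic polynomials over $\mathbb F_q$ in variables $y_1,\ldots,y_g,z_1,\ldots,z_g$. Note that $\log q=L^{o(1)}$ and $|\Q|=q^{O(g^2)}=n^{o(1)}$.

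A \emph{type} is a pair $i=(a,\alpha)\in[g]\times[s]$, and $a$ is its \emph{group}. Let $\ell_i=y_a+\alpha z_a$, and let $\Q_i\subseteq\Q$ be the $2g$-dimensional space of multiples of $\ell_i$. For $i\ne j$, unique factorization shows that $\Q_i\cap\Q_j$ is spanned by $\ell_i\ell_j$. So the spaces $\Q_i+\Q_j$ ($i\ne j$) all have the same dimension. There are fewer than $q$ of them, so they have a common complement $\mathcal Z$. (Build it one vector at a time, using the fact that fewer than $q$ proper subspaces cannot cover $\Q$.) Fix distinct nonzero scalars $c_i$, one for each type.

Independently give each vertex a uniform type $i$ and a uniform coset of $\Q_i$. For $(P,Q)\in\Q\times\mathcal Z$, the \emph{block} $W(P,Q)$ consists of the vertices whose coset is $P+c_iQ+\Q_i$, where $i$ is the type of the vertex. There are $T=|\Q||\mathcal Z|=n^{o(1)}$ blocks, each of expected size $nq^{2g}/|\Q|$. By richness and Chernoff's bound we may fix an outcome in which:
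\begin{itemize}
\item all blocks, and their intersections with groups, are good;
\item all blocks and types, and the intersections of blocks with groups and with types, have $1+o(1)$ times their expected sizes;
\item every vertex has at most $2|W|/L^{20}$ neighbors in $G-H$ in each block $W$.
\end{itemize}

Let $P_{ab}=P_{ba}\in\{0,\ldots,q-1\}$ be the coefficient of $y_ay_b$ in $P$. List the blocks as $W_1,\ldots,W_T$ in nonincreasing order of the integer $\sum_{a\le b}P_{ab}$.

\mn
\emph{Claim 1.} Two vertices of different types, with groups $a$ and $b$, lie together in exactly $q$ blocks. If $W(P,Q)$ is one of these, then exactly $P_{ab}$ of the others come after it.

\smallskip
Indeed, let the cosets of the two vertices be $P'+\Q_i$ and $P''+\Q_j$. We need $(c_i-c_j)Q\equiv P'-P''$ modulo $\Q_i+\Q_j$, which has a unique solution $Q\in\mathcal Z$. The possible $P$ then form a coset of $\Q_i\cap\Q_j$. The only monomial of $\ell_i\ell_j$ not involving a $z$ is $y_ay_b$. So along this coset $P_{ab}$ takes each value once, and the other terms of $\sum_{a'\le b'}P_{a'b'}$ are constant. This proves the claim.

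\mn
For a block $W$ of size $m$ let $\mu_k=m^{k-2}p^{\binom k2-1}/(k-2)!$, and define $\mu_{k+2}$ in the same way.

\mn
\emph{Claim 2.} There is a weighting $w_W$ of the $k$-cliques of $H[W]$, with values in $[0,2/\mu_k]$, such that $w_W(e)=1$ for each $e\in H[W]$.

\smallskip
We use the local corrections of \cite{BKLMO,GKLO}. For an edge $e$ and a $k$-set $K$, let
\[
\psi_e(K)=\frac2{k(k-1)},\quad-\frac{k-2}{k(k-1)},\quad\frac{k-2}k
\qquad\text{according as}\quad|K\cap e|=2,\ 1,\ 0.
\]
If $e,f$ are edges of a $(k+2)$-clique $K'$, direct calculation shows that the sum of $\psi_e(K)$ over $f\subseteq K\subseteq K'$ is $1$ for $f=e$ and $0$ otherwise.

By Lemma~\ref{Robust}, each $e\in H[W]$ lies in $(1-\zeta_e)\mu_k$ cliques of size $k$ and in $N_e\ge\mu_{k+2}/2$ cliques of size $k+2$ in $H[W]$, where $|\zeta_e|\le L^{-17}$. Set
\[
w_W(K)=\frac1{\mu_k}+\sum_{K'\supseteq K}\ \sum_{e\subseteq K'}\frac{\zeta_e}{N_e}\psi_e(K),
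\]
with $K'$ running over the $(k+2)$-cliques of $H[W]$. Then $w_W(e)=1$ for all $e$. Since $W$ is good, there are at most $m^2p^{2k+1}=k(k-1)\mu_{k+2}/\mu_k$ choices of $K'$. The double sum is thus $O(k^4L^{-17}/\mu_k)$, which proves the claim.

\mn
\emph{Weights.}
Let $u=\lceil30L/g\rceil$. Call a clique \emph{proper} if its vertices have distinct types and no group contains more than $u+1$ of them. If the ends of $e\in H[W]$ have different types, then the proportion of improper cliques among the $k$-cliques of $G[W]$ containing $e$ is $O(k^2/s)$. For repeated types this follows from Lemma~\ref{Robust}, with $F$ the graph of pairs of equal type. For crowded groups, choose the group and the $u$ nonroots that are to lie in it, and count one vertex at a time. By goodness the proportion is at most $2g\binom ku(2/g)^u\le2g2^{-u}=o(1/s)$.

For $P\in\Q$ let $\xi_{ab}=\log\frac{q+1}{P_{ab}+1}$. Call $P$ and its blocks \emph{balanced} if
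\begin{equation}\label{bal}
\sum_{a\in I,\,b\in I'}(\xi_{ab}-1)\le g^{7/4}\qquad\text{for all }I,I'\subseteq[g].
\end{equation}
For uniform $P$ the $\xi_{ab}$ ($a\le b$) are independent and lie in $[0,\log(q+1)]$. Their mean is at most $1$, because $q!\ge((q+1)/e)^q$. By Hoeffding's inequality, the proportion of unbalanced $P$ is at most
\begin{equation}\label{unbal}
4^g\exp[-g^{3/2}/(2\log^2(q+1))]\le\exp[-g^{1.4}].
\end{equation}

Define $x_\tau(K)=w_{W_\tau}(K)/(q+1)$ if $W_\tau$ is balanced and $K$ is a proper $k$-clique of $H[W_\tau]$, and $x_\tau(K)=0$ otherwise. If $W_\tau$ is balanced and $e\in H[W_\tau]$ has ends of different types, then
\begin{equation}\label{xe}
1-O(k^2/s)\le(q+1)x_\tau(e)\le1 .
\end{equation}
In all other cases $x_\tau(e)=0$. By Claim 1, the first two hypotheses of Theorem~\ref{Nib} hold with $\eta=1/(2q+2)$.

\mn
\emph{Claim 3.} Condition \eqref{spread} holds with $\gamma=\eps/2$.

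\smallskip
We may assume that $W_\tau=W(P,Q)$ is balanced and that $S$ is a proper clique in it, of size $j$ with $3\le j\le k$. Say $S$ has $n_a$ vertices in group $a$. By Claim 1 and \eqref{xe}, an edge of $S$ with groups $a,b$ has $\rho_\tau(e)\ge(P_{ab}+1)/(q+1)$. A bilinear form on a product of boxes attains its maximum at a corner, so \eqref{bal} gives
\[
\sum_{e\subseteq S}\log\frac1{\rho_\tau(e)}\le\frac12\sum_{a,b}n_an_b\xi_{ab}
\le\frac{j^2}2+(u+1)^2g^{7/4}=\frac{j^2}2+O(L^{31/16}).
\]
The left side is also at most $j^2\log(q+1)$. Using this second bound when $j\le L^{0.99}$, we see that the left side is always at most $j^2/2+o(jL)$. Goodness of $W_\tau$ gives $x_\tau(S)\le4(k/m)^{j-2}p^{-\binom j2}$, where $m=|W_\tau|=n^{1-o(1)}$. Therefore
\[
\log\frac{x_\tau(S)}{\prod_{e\subseteq S}\rho_\tau(e)}\le-(j-2)L+\frac{j^2}2\log\frac ep+o(jL).
\]
For $j\le\sqrt L$ this is at most $-(1/3-o(1))jL$. For larger $j$ it is at most $-(\eps-o(1))jL$, by \eqref{krange}. This proves the claim.

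\mn
It remains to bound $\sum_{e\ni v}\rho_T(e)$. At most $2n/s$ vertices have the type $i$ of $v$. For each $P$ at most one block $W(P,Q)$ contains $v$, since $\mathcal Z\cap\Q_i=0$. So by \eqref{unbal}, at most $2nq^{2g}\exp[-g^{1.4}]\le n/s$ vertices share an unbalanced block with $v$. Every other edge at $v$ has $\rho_T(e)=O(k^2/s)$, by Claim 1 and \eqref{xe}. Theorem~\ref{Nib} now gives a leave of maximum degree $O(nk^2/s)=n/L^{\omega(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{Nib}}\label{PNib}

We run a random process in continuous time $t\in[0,T]$, with $R_t$ the graph of available edges and $R_0=H$. As in many nibble arguments (e.g.\ \cite{GPW}), we discard some edges in order to regularize survival probabilities. We also switch the process off whenever it looks irregular. This makes small sets of edges survive almost independently \emph{by construction}, and we can then show that the switch is never used.

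Extend $\rho_t(e)$ to real $t$ by linear interpolation. For a set $F$ of edges, and for $S$ an edge or triangle of $H$ and $t\le\tau$, let
\[
Z_t(F)=\prod_{f\in F}\frac{\mathbf 1_{\{f\in R_t\}}}{\rho_t(f)},\qquad
Y^\tau_t(S)=\sum_{K\supseteq S}x_\tau(K)\,Z_t\big(E(K)\setminus E(S)\big).
\]
Consider the conditions
\begin{equation}\label{caps}
Y_t^\tau(e)\le(1+\eta)x_\tau(e)\ \text{ for all edges }e,\qquad
Y_t^\tau(S)\le n^{-2\gamma}\ \text{ for all triangles }S.
\end{equation}

For $\tau-1<t<\tau$ the process is as follows. While \eqref{caps} holds for this $\tau$, each $k$-clique $K$ is added to the packing, and its edges removed from $R_t$, at rate $x_\tau(K)Z_t(E(K))/(1+\eta)$. While \eqref{caps} fails, no clique is added. In both cases an available edge $e$ is covered at rate at most
\[
\lambda_t(e):=x_\tau(e)/\rho_t(e)=-\tfrac{d}{dt}\log\rho_t(e).
\]
We also \emph{discard} $e$ (by itself) at the rate that makes its total rate of removal exactly $\lambda_t(e)$.

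By \eqref{caps}, two given edges are removed simultaneously at rate at most $\eta^{-3}n^{-2\gamma}$. So if $F\subseteq R_t$, the rate at which $F$ loses an edge is $\sum_{f\in F}\lambda_t(f)$ minus a nonnegative term that is at most $|F|^2\eta^{-3}n^{-2\gamma}$. It follows that $Z_t(F)$ is a submartingale, and that
\begin{equation}\label{indep}
\E Z_t(F)\le\exp[T|F|^2\eta^{-3}n^{-2\gamma}]\le2\qquad\text{if }|F|\le n^{\gamma/2}.
\end{equation}

\mn
\emph{Claim 1.} W.h.p.\ \eqref{caps} holds for all $\tau$ and all $t\le\tau$.

\begin{proof}
Let $j=\lceil L^2/\eta\rceil$. For $k$-cliques $K_1,\ldots,K_j\supseteq S$ put $S_i=K_i\cap(S\cup K_1\cup\dots\cup K_{i-1})$. Expanding the $j$th power and using \eqref{indep}, we get
\[
\E\,Y_\tau^\tau(S)^j\le2\sum_{K_1,\ldots,K_j}\ \prod_{i=1}^j\Big(x_\tau(K_i)\prod_{f\in E(S_i)\setminus E(S)}\rho_\tau(f)^{-1}\Big).
\]
Fix $K_1,\ldots,K_{i-1}$ and sum the $i$th factor over $K_i$. By \eqref{spread}, the terms with $|S_i|\ge3$ contribute at most $\sum_{h\ge3}(jk)^hn^{-\gamma h}=n^{-3\gamma+o(1)}$. Other terms occur only if $S$ is an edge, and they contribute at most $x_\tau(S)$. So the $j$th moment is at most $n^{(-3\gamma+o(1))j}$ for a triangle, and at most $3x_\tau(e)^j$ for an edge $e$. (Recall that $x_\tau(e)\ge\eta$ unless $Y^\tau(e)$ vanishes identically.)

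Now apply Doob's maximal inequality to the submartingale $Y_t^\tau(S)^j$. Each inequality in \eqref{caps} fails at some $t\le\tau$ with probability $n^{-\omega(1)}$, and there are at most $Tn^3$ of them.
\end{proof}

\noindent
\emph{Claim 2.} W.h.p.\ $Y_t^\tau(e)\ge(1-\eta)x_\tau(e)$ for all $e$, $\tau$ and $t\le\tau$.

\begin{proof}
Fix $e,\tau$ with $x_\tau(e)\ge\eta$. Let $Y_t$ be $Y_t^\tau(e)$, stopped when \eqref{caps} first fails for this $\tau$; note that $Y_0=x_\tau(e)$. Between jumps $Y_t$ increases at speed at most $2k^2/\eta$, and all its jumps are downward. Its drift is nonnegative, so the sum over possible jumps of rate times size is also at most $2k^2/\eta$.

Removing an edge $f\ne e$ affects only terms with $K\supseteq e\cup f$. By the bound on triangles in \eqref{caps}, these terms sum to at most $\eta^{-2}n^{-2\gamma}$. So every jump has size at most $b=k^2\eta^{-2}n^{-2\gamma}$.

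Let $\theta=n^{\gamma/2}$ and $M_t=\exp[\theta(Y_0-Y_t)]$. Since $e^z\le1+z+z^2$ on $[0,1]$, the drift of $M_t$ is at most $(2\theta^2bk^2/\eta)M_t\le M_t/T$. Thus $e^{-t/T}M_t$ is a supermartingale, and the probability that $Y_t$ ever drops to $Y_0-\eta^2$ is at most $\exp[1-\theta\eta^2]=n^{-\omega(1)}$. A union bound and Claim 1 finish the proof.
\end{proof}

As long as the bounds in the two claims hold, each $e$ is discarded at rate at most $2\eta\lambda_t(e)$. Also $\int_0^T\lambda_t(e)\,dt\le\log(1/\eta)$. So the number of edges discarded at a vertex during this time is dominated by a Poisson variable of mean $2\eta n\log(1/\eta)$. Hence w.h.p.\ every vertex has at most $4\eta n\log(1/\eta)$ discarded edges.

Finally, let $D$ be the degree of $v$ in $R_T$, let $\mu=\sum_{e\ni v}\rho_T(e)$, and keep $j=\lceil L^2/\eta\rceil$. By \eqref{indep} we have $\E\binom Dj\le2\mu^j/j!$, so $\pr(D\ge2\mu+j)\le2^{1-j}$. The leave consists of $R_T$ and the discarded edges, and $j\le\eta n$, so the theorem follows.\qed

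\section{Proof of Theorem~\ref{Abs}}\label{PAbs}

We first absorb a single small graph. The idea of transforming it step by step into a decomposable graph is from Barber, K\"uhn, Lo and Osthus \cite{BKLO}. For fixed $k$, absorbers of essentially the density below were found in \cite{DKP}. What we need in addition is polynomial size and few neighbors among the roots.

\begin{lem}\label{Small}
Let $D$ be a divisible graph with $m\ge1$ edges and no isolated vertices. There is a $(k+1)$-sparse graph $\Gamma$ with root set $V(D)$ and $O(k^6m^2)$ vertices, in which each nonroot is adjacent to at most two roots, such that $\Gamma$ and $\Gamma\cup D$ are both decomposable.
\end{lem}

\begin{proof}
Let $D_0$ consist of an anti-edge on each edge of $D$, together with a disjoint \emph{spare} $K_k$, all nonroots being new and distinct. Then $D\cup D_0$ is decomposable, so $D_0$ is divisible. It has $m_0\le k^2m$ edges.

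We will define graphs $D_1,\ldots,D_t$, with $D_t$ decomposable. Each $D_i$ comes from $D_{i-1}$ by a \emph{shift}. This replaces a star $S_i$, with center $x$ and leaves $y_1,\ldots,y_{k-1}$, by the star $S_i'$ with the same leaves and a different center $x'$. No edge of $S_i'$ will have occurred in any earlier graph of the sequence.

With each shift we associate a graph $T_i$. Take new vertices $z_{ab}$ ($a\in[k-1]$, $b\in[k-2]$). Put a clique on each \emph{row} $\{y_a,z_{a1},\ldots,z_{a,k-2}\}$ and on each \emph{column} $\{z_{1b},\ldots,z_{k-1,b}\}$, and join every $z_{ab}$ to $x$ and $x'$. Adding $x$ to each row and $x'$ to each column decomposes $T_i\cup S_i$. Exchanging the roles of $x$ and $x'$ decomposes $T_i\cup S_i'$. Now set
\[
\Gamma=D_0\cup\bigcup_i(T_i\cup S_i')=D_t\cup\bigcup_i(T_i\cup S_i).
\]
Both unions are edge-disjoint. The first shows that $\Gamma\cup D$ is decomposable, and the second that $\Gamma$ is.

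We now describe the shifts. First split the edges of $D_0$ at each root into stars of size $k-1$, and shift each star to a new vertex. Ignoring isolated vertices, we then have the spare together with a $(k-1)$-regular graph $D'$. By divisibility, the number of vertices of $D'$ is a multiple of $k$.

A \emph{switch} replaces disjoint edges $xa,yb$ by the nonedges $xb,ya$. At most $2m_0$ switches turn $D'$ into a disjoint union of $k$-cliques. This is the Havel--Hakimi argument (see \cite[Sec.~1.3]{West}): given two graphs with the same degrees, fix a vertex $v$ and $d(v)$ other vertices of largest degree. In each graph at most $d(v)$ switches make these the neighbors of $v$. Then delete $v$ and repeat.

To \emph{renew} a vertex of degree $k-1$ is to shift its star to a new vertex. If the spare has vertices $c_0,\ldots,c_{k-1}$, we carry out the above switch as follows.
\begin{enumerate}
\item Shift the star at $c_0$ to $x$.
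\item Shift the star at $x$ with leaves $a,c_2,\ldots,c_{k-1}$ to $y$.
\item Renew $c_2,\ldots,c_{k-1}$ in turn, obtaining $c_2',\ldots,c_{k-1}'$.
\item Shift the star at $y$ with leaves $b,c_2',\ldots,c_{k-1}'$ to $x$.
\item Shift the star at $x$ with leaves $c_1,c_2',\ldots,c_{k-1}'$ to a new vertex.
\item Renew every nonisolated vertex in turn.
\end{enumerate}
This performs the switch and restores the spare. Before each such round, any pair of nonisolated vertices that has ever been an edge is still an edge. This is clear for the first round, and step 6 ensures it for later ones. Consequently no edge is ever added twice. Each round has $O(m_0)$ shifts, so $\Gamma$ has $O(k^2m_0^2)$ vertices.

The roots are independent in $\Gamma$. Their only neighbors are the nonroots of the anti-edges in $D_0$, which see two roots, and the $z_{ab}$ of the initial shifts, which see one.

It remains to orient $\Gamma$. In $T_i$ the vertices $z_{ab}$ induce a $(2k-5)$-regular graph, which can be oriented with outdegrees at most $k-2$. Direct the other three edges at each $z_{ab}$ away from it. Direct each edge of $D_0$ away from a nonroot. Direct $S_i'$ away from its center if the center is a new vertex, and towards the center otherwise. A vertex other than the $z_{ab}$'s then gets at most $k-1$ outgoing edges when it is created. It gets at most two more in steps 1, 2 and 4 before it is renewed. So $\Gamma$ is $(k+1)$-sparse.
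\end{proof}

Next we break an arbitrary divisible graph into small divisible pieces. Here a \emph{pair} may be a loop $uu$, and a \emph{vector} $w$ is an integer combination of pairs from $[n]$. Its degrees $d_w(u)$ count loops twice. It is \emph{divisible} if its degrees are multiples of $k-1$ and the sum of its coefficients is a multiple of $\binom k2$.

\begin{lem}\label{Split}
For any graph $X$ on $[n]$ with $\Delta(X)\le\Delta$, there is a list $\B$ of sets of size at most four with the following properties. Each edge of $X$ lies in a member of $\B$, and each vertex lies in $O(L\sqrt{n\Delta})$ members. Every divisible $Y\subseteq X$ equals $\sum_{B\in\B}w^B$, where $w^B$ is a divisible vector supported on the pairs inside $B$.
\end{lem}

\begin{proof}
Let $\bar u=\lceil u/2\rceil$, and extend this map to pairs and linearly to vectors. It preserves divisibility. For $0\le i\le h=\lceil\log_2n\rceil$, let $X_i$ be the set of images of edges of $X$ under $i$ applications of the map. A vertex lies in at most $\min\{2^i\Delta,2n/2^i\}\le\sqrt{2n\Delta}$ pairs of $X_i$. Let $\B$ list the sets $\{u,v,\bar u,\bar v\}$ for $uv\in X_i$ and $0\le i\le h$. The first two properties follow.

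Put $\omega_u=u\bar u-\bar u\bar u$. For any vector $w$,
\[
w-\bar w=\sum_{uv}w_{uv}\,(uv-\bar u\bar v-\omega_u-\omega_v)+\sum_ud_w(u)\,\omega_u .
\]
Each expression in parentheses has all degrees zero and coefficient sum zero. If $w$ is divisible, then so is each $d_w(u)\omega_u$. If also $w$ is supported on $X_i$, then each nonzero term lies inside a member of $\B$. Apply the identity $h$ times, starting from $Y$. What is left is a divisible multiple of the loop at vertex $1$, supported on $X_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Abs}]
We extend the definition of anti-edges to loops. The anti-edge on $uu$ has the single root $u$, and consists of anti-edges on $uv$ and $uv'$ and the edge $vv'$, where $v,v'$ are new. For any pair $e$, the anti-edge on $e$ is a gadget with at most $2k$ vertices, and adding $e$ to it gives a divisible vector.

Let $N=k(k-1)$, and take $\B$ from Lemma~\ref{Split} with $\Delta=n/L^{C_0}$. For each pair $e$, list the members of $\B$ containing it as $B_1,\ldots,B_t$, and take $tN$ anti-edges on $e$, numbered $1,\ldots,tN$. Each vertex is a root of at most $nL^{O(1)-C_0/2}$ of these. If $C_0$ is large, Lemma~\ref{Greedy} (with all assigned sets equal to $[n]$) gives edge-disjoint copies in $G-F$. Their union $A_1$ has maximum degree at most $nL^{O(1)-C_0/4}$.

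Suppose $Y\subseteq X$ is divisible, with $Y=\sum w^B$ as in Lemma~\ref{Split}. For each pair $e$ and $0\le i\le t$, let $c_i\in\{0,\ldots,N-1\}$ satisfy
\[
c_i\equiv Y_e-w_e^{B_1}-\dots-w_e^{B_i}\pmod N .
\]
Thus $c_0=Y_e\in\{0,1\}$ and $c_t=0$. Give $B_i$ the anti-edges on $e$ whose numbers lie in the interval $((i-1)N+c_{i-1},\,iN+c_i]$. If $e\in Y$, then anti-edge number $1$ is left over, and it forms a $k$-clique with $e$. All other anti-edges have been given away.

The number of anti-edges on $e$ received by $B$ is congruent to $-w_e^B$ modulo $N$. So the union $D_B$ of all the anti-edges received by $B$ is divisible. We have therefore partitioned $A_1\cup Y$ into $k$-cliques and the divisible graphs $D_B$.

A set $B$ contains at most ten pairs. So as $Y$ varies, $D_B$ takes at most $N^{20}$ values, each with $O(k^4)$ edges. For each $B$ and each of these values take the gadget of Lemma~\ref{Small}, which has $L^{O(1)}$ vertices. A given anti-edge can be received by at most two members of $\B$, so each vertex is a root of at most $2N^{20}\Delta(A_1)$ of these gadgets. Lemma~\ref{Greedy} gives edge-disjoint copies in $G-F-A_1$, whose union $A_2$ has maximum degree at most $nL^{O(1)-C_0/8}$.

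Let $A=A_1\cup A_2$. For large enough $C_0$ we have $\Delta(A)\le n/L^{21}$. To decompose $A\cup Y$, combine each $D_B$ with its gadget, and decompose the other gadgets by themselves.
\end{proof}

\section{Upper bound}\label{UB}

We prove Theorem~\ref{Main}(b) by showing that there are too few packings. As in \cite{AK}, the constraint we use is that the cliques through a vertex are otherwise disjoint. To get the right constant we count the resulting matchings by the method of Kleitman and Winston \cite{KW}.

W.h.p.\ $G_{n,1/2}$ has no clique larger than $3L$ and no degree larger than $(1/2+n^{-1/3})n$. So we may assume $\kappa:=k/L\in[1,3]$. Let $d=(1/2+n^{-1/3})n/(k-1)$. Let $\mathcal P_t$ be the set of sequences $(A_1,\ldots,A_t)$ of $k$-subsets of $[n]$ in which any two sets share at most one vertex and each vertex lies in at most $d$ sets. We will show that, uniformly in $k$ and $t$,
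\begin{equation}\label{count}
|\mathcal P_t|\le\exp[(\Phi(\kappa)+o(1))n^2],\qquad
\Phi(\kappa)=\int_0^1\!\!\int_0^{1/2}\big(\kappa^{-1}+u\log(1-y)\big)_+\,dy\,du .
\end{equation}

This is enough. The function $\Phi$ is strictly decreasing. At $\kappa^*=2/\log(2e)$ the integrand is positive throughout, so
\[
\Phi(\kappa^*)=\frac{1+\log2}4-\frac{1-\log2}4=\frac{\log2}2 .
\]
Consider the graphs formed by the cliques of a member of some $\mathcal P_t$, with $(1+\eps)k^*\le k\le3L$, and at most $cn^2$ further edges. Their number is at most
\[
\exp\big[\big(\Phi((1+\eps)\kappa^*)+c\log(e/c)+o(1)\big)n^2\big],
\]
which is $o(2^{\binom n2})$ for small $c$. So w.h.p.\ every packing of $G=G_{n,1/2}$ with such a $k$ misses at least $cn^2$ edges. Since $\binom k2J_k(G)=e(G)-O(kn)$, Theorem~\ref{Main}(b) follows.

\mn
To prove \eqref{count} we may assume $t\le nd/k$. Call an incidence $v\in A_i$ \emph{normal} if
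\[
v>nk^{-1/6}\qquad\text{and}\qquad|A_i\cap[v-1]|\ge l_v:=\lfloor kv/n-k^{2/3}\rfloor .
\]
In a uniformly random member of $\mathcal P_t$, each $A_i$ is a uniform $k$-set. By Chebyshev's inequality the expected number of abnormal incidences is $o(tk)$. So at least half the members of $\mathcal P_t$ have $o(n^2/k)$ abnormal incidences, and we count only these.

First specify the abnormal incidences, in $\exp[o(n^2)]$ ways. Then specify the normal incidences at each $v>nk^{-1/6}$, in increasing order of $v$. When we reach $v$, the sets $A_i\cap[v-1]$ are known. For each of them having at least $l=l_v$ elements, call the set of its first $l$ elements a \emph{candidate}. Two candidates share at most one vertex, and the normal incidences at $v$ correspond to a matching $\mathcal M$ of at most $d$ candidates.

Repeat the following until no candidate remains. Take the first remaining candidate that meets the largest number of remaining candidates. If it is not in $\mathcal M$, delete it. If it is in $\mathcal M$, \emph{record} it and delete all candidates that meet it.

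Suppose $j$ sets have been recorded and $a>n$ candidates remain. These lie in a set of $w_j=v-1-jl$ vertices. By Cauchy--Schwarz, one of them meets at least $al^2/w_j-l\ge al(l-1)/w_j$ of them. So the next record multiplies the number of candidates by at most $(1-l/w_j)^{l-1}$. By induction, the number of candidates after $j$ records is at most
\[
a_j=\max\Big\{n,\ n^2\Big(1-\frac{jl}{v-1}\Big)^{l-1}\Big\}.
\]

The set of the first $j$ records determines the candidates remaining just after the $j$th record. So we may specify $\mathcal M$ in consecutive batches of $b=\lceil n/L^2\rceil$ records, the last of which may be smaller. This bounds the number of choices for $\mathcal M$ by $\prod_{0\le i\le d/b}(ea_{ib}/b)^b$. With $u=v/n$ and $y=jk/n\le1/2+o(1)$, we have
\[
\log(ea_j/b)=\big(L+ku\log(1-y)\big)_++o(L).
\]
Thus the logarithm of the number of choices at $v$ is at most
\[
n\int_0^{1/2}\big(\kappa^{-1}+u\log(1-y)\big)_+\,dy+o(n).
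\]
Summing over $v$ gives \eqref{count}.\qed

\end{document}
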